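\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=2.8cm]{geometry}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Loc{\operatorname{Loc}[\Phi]}
\newcommand\W{\mathcal W}
\newcommand\B{\mathcal B}
\newcommand\X{\mathcal X}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[The mass of localised height functions]{The mass and the two-point function\\ of localised height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study integer-valued height functions on $\Z^2$ with a super-Gaussian potential $V$, such as the solid-on-solid and discrete Gaussian models. Lammers proved that in the localised phase the covariance is $e^{-(1+o(1))\|x\|_V}$ for some norm $\|\cdot\|_V$. We strengthen this in the whole localised phase.
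\begin{itemize}
\item \textbf{Regularity of the mass:} The norm is a continuous function of the potential, also across the transition, and is analytic in the localised phase. This proves a conjecture of Lammers.
\item \textbf{Exact asymptotics:} The covariance is $|x|^{-2}e^{-\|x\|_V}$ times an asymptotic series in $1/|x|$ with positive leading term. The norm is twice the free energy of a step, and is strictly convex.
\end{itemize}
The proofs use no dual spin model. They rest on an inequality which says that steps repel each other.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preface}
A two-dimensional height function is either localised or delocalised, and the passage from one phase to the other is the height function counterpart of the Berezinskii--Kosterlitz--Thouless (BKT) transition. The dichotomy theory of Lammers~\cite{L} shows that this transition is sharp: localisation forces exponential decay of the covariance. That theorem leaves two questions about the localised phase.
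\begin{itemize}
\item[Q1.] Can the rate of decay have a singularity inside the phase?
\item[Q2.] What is the actual size of the covariance?
\end{itemize}
We answer both for every super-Gaussian potential, at all temperatures up to the transition.

\subsection{Definitions and main results}

\begin{definition}[Potentials and phases]
The class $\Phi$ of \emph{super-Gaussian potentials} consists of the even, convex, unbounded functions $V:\Z\to\R$ for which $V(a+1)-2V(a)+V(a-1)$ is nonincreasing in $a\geq0$. We normalise $V(0)=0$. A sequence converges in the topology $\mathcal T$ if $e^{-V}$ converges uniformly and $\lim_a V(a)/a$ converges in $[0,\infty]$.

For finite $\Lambda\subset\Z^2$, the measure $\mu_\Lambda$ gives each $h:\Z^2\to\Z$ vanishing off $\Lambda$ a probability proportional to $\exp(-\sum_{uv}V(h_u-h_v))$, where the sum is over edges. We write $V\in\Loc$ if $\sup_\Lambda\mu_\Lambda[h_0^2]<\infty$.
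\end{definition}

The class contains $\beta|a|^\gamma$ for all $\beta>0$ and $\gamma\in[1,2]$. By \cite[Theorems~2 and~5]{L}, the set $\Loc$ is open. For $V\in\Loc$ the measures $\mu_\Lambda$ have a limit $\mu$, in which $h_0$ has exponential tails, and there is a norm such that
\begin{equation}\label{eq:L}
\mu[f(h_0)f(h_x)]=e^{-(1+o(1))\|x\|_V}\qquad\text{for }f\in\{\operatorname{id},\operatorname{sign}\}.
\end{equation}
Off $\Loc$ one sets $\|\cdot\|_V\equiv0$. The \emph{mass} is $\|(1,0)\|_V$.

\subsubsection{Regularity of the mass}
Conjecture~7 of \cite{L} states that the norm is continuous on $\Phi$, and analytic on $\Loc$ for a natural analytic structure. We use the following structure. Let $\B_V$ be the Banach space of even functions $U:\Z\to\mathbb C$ with $U(0)=0$ and
\[
\|U\|:=\sup_{a\geq0}\frac{|U(a+1)-U(a)|}{V(a+1)-V(a)}<\infty.
\]
It contains $V$ and all even Lipschitz functions vanishing at $0$.

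\begin{bigtheorem}[Regularity of the mass]\label{thm:mass}\leavevmode
\begin{enumerate}
\item The map $V\mapsto\|\cdot\|_V$ is continuous on $(\Phi,\mathcal T)$, uniformly on the unit circle.
\item Let $V\in\Loc$ and $x_0\in\R^2\setminus\{0\}$. There is a holomorphic function on a neighbourhood of $(0,x_0)$ in $\B_V\times\mathbb C^2$ whose value at $(U,x)$ is $\|x\|_{V+U}$ whenever $x$ is real and $V+U\in\Phi$. The free energy extends holomorphically in the same way.
\end{enumerate}
In particular, the mass of $\beta V$ is continuous in $\beta>0$, and analytic wherever it is positive.
\end{bigtheorem}

\subsubsection{Exact asymptotics}
A \emph{step} is an interface between the heights $0$ and $1$. Its free energy $\sigma$ is defined in Section~\ref{sec:statements}. Below, $|x|$ is the Euclidean norm.

\begin{bigtheorem}[Exact asymptotics]\label{thm:oz}
Let $V\in\Loc$ and $f\in\{\operatorname{id},\operatorname{sign}\}$. There are analytic functions $A_0>0,A_1,A_2,\dots$ on the unit circle such that, for each $J\geq1$ and uniformly as $|x|\to\infty$,
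\[
\mu[f(h_0)f(h_x)]=\frac{e^{-\|x\|_V}}{|x|^{2}}\Big(\sum_{j<J}\frac{A_j(x/|x|)}{|x|^{j}}+O(|x|^{-J})\Big).
\]
Moreover $\|\cdot\|_V=2\sigma$, and the unit sphere of this norm is an analytic curve of positive curvature.
\end{bigtheorem}

Our constants are not uniform near the transition, and we obtain no rate for the vanishing of the mass. The space $\B_V$ does not allow one to vary the exponent $\gamma$ in $\beta|a|^\gamma$, so in that parameter we only prove continuity.

\subsection{Developments in the field}

\subsubsection{Height functions}
Since \cite{L}, the localised phase has mainly been approached through dual spin models. For the dual of the XY model, the mass is twice the XY mass \cite{L2}, and twice the slope of the surface tension at its corner \cite{DL}. D'Alimonte and Lammers \cite{DAL} proved analyticity of the free energy of the disordered XY and Villain models, and hence of the localised discrete Gaussian model. The preprints \cite{O1,O2} treat the essential singularity of the XY correlation length and the scaling limit of the delocalised discrete Gaussian model. Analyticity of the correlation length was recently proved for subcritical random-cluster and Potts models by D'Alimonte and Gassmann \cite{DG}.

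\subsubsection{Ornstein--Zernike theory}
We use the skeletons and renewal decompositions of Campanino, Ioffe and Velenik \cite{CI,CIV}. For level lines of height functions such a theory is available at low temperature through cluster expansions; see for instance \cite{CKL}. The usual planar prefactor is $|x|^{-1/2}$. The prefactor $|x|^{-2}$ is known from the exact solution of the low-temperature Ising model, and Bricmont and Fr\"ohlich \cite{BF} explained it by the presence of two non-crossing lines. Campanino, Ioffe and Louidor \cite{CIL} proved it for finite connections in supercritical Bernoulli percolation; see also \cite{DA}.

\subsubsection{Other borrowed ideas}
Our capacities and reflections are forms of the total energies and cluster swaps of Sheffield \cite{S}. Truncated domains come from \cite{L}, and monotonicity of $|h|$ from Lammers and Ott \cite{LO}. The induction in Section~\ref{sec:III} follows the complete analyticity method of Dobrushin and Shlosman \cite{DS}. The surgery in Section~\ref{sec:IV} is a version of Kesten's pattern argument \cite{K}. The device which makes interactions positive in Section~\ref{sec:renewal} goes back to \cite{DKS}.

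\subsection{A repulsion inequality for steps}
There are three obstacles. First, a general $V\in\Phi$ comes with no ferromagnetic dual spin model, so Ginibre's inequality is unavailable. Second, all integer heights are equally good phases. The volume of a cluster therefore has no exponential tail, and a step could be wetted by further steps. Third, the two steps which bound a long cluster could form a bound state, or be on the verge of doing so. This would give the prefactor $|x|^{-1/2}$ or $|x|^{-1}$.

Lemma~\ref{I} deals with all three. It bounds the weight of several steps by the product of their separate weights, with constant one. The constant matters for the third obstacle: two steps on the verge of binding would weigh twice as much as two independent steps that end in the same order (Lemma~\ref{lem:res}).

\subsection{Proof organisation}
\begin{itemize}
\item \textbf{Part 1} introduces the contour representation (Section~\ref{sec:rep}), states four ingredients (Section~\ref{sec:statements}), and derives the theorems from them (Sections~\ref{sec:renewal}--\ref{sec:mass}).
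\item \textbf{Part 2} proves the ingredients, in order. It does not use Sections~\ref{sec:renewal}--\ref{sec:mass}.
\item \textbf{Part 3} deduces analyticity of the mass of the XY model.
\end{itemize}

\part{Proof of the main results}

\section{Contour representation of height functions}\label{sec:rep}

Fix $V\in\Loc$. Its increments on $\Z_{\geq0}$ are at least $V(1)>0$. Constants $c,C>0$ may depend on $V$ and change from line to line. Distances and diameters are taken in $\ell^\infty$, and $B_r(y)$ is the closed ball.

\subsection{Domains and capacities}
For integers $\tau,k\geq0$ put
\[
V_\tau(a)=V(\tau+|a|)-V(\tau),\qquad \pi_\tau(k)=e^{-V_\tau(k)}-e^{-V_\tau(k+1)}.
\]

\begin{definition}[Domains]
A \emph{domain} $D$ declares each vertex \emph{free} or \emph{frozen}, and each edge \emph{active} or \emph{inert}. Inert edges join frozen vertices. Each active edge has a \emph{truncation} $\tau_e\geq0$, which is zero if both endpoints are free. The domain is \emph{finite} if it has finitely many active edges, and \emph{simple} if each frozen vertex is joined to infinity by inert edges.

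Let $D$ be finite, and let $\xi$ give \emph{labels} in $\{0,1\}$ to the frozen vertices. A \emph{configuration} is a height function $h$ extending $\xi$, together with integer \emph{capacities} $k_{uv}\geq|h_u-h_v|$, with equality on inert edges. Its weight is $\prod_{e\text{ active}}\pi_{\tau_e}(k_e)$. We write $Z_D^\xi[A]$ for the weight of an event, $Z_D^\xi$ for the total weight, and $\mu_D^\xi$ for the probability measure. We omit $\xi$ when it is zero.
\end{definition}

Summing over $k$ gives the height function with edge potentials $V_{\tau_e}$. For $\xi=0$, neither $Z_D$ nor the law of $h$ depends on which edges between frozen vertices are inert. When we freeze vertices, all such edges become inert unless we say otherwise. The identity
\begin{equation}\label{eq:shift}
\pi_\tau(k+j)=e^{-V_\tau(j)}\pi_{\tau+j}(k)
\end{equation}
lets us \emph{transfer} $j$ units from the capacity of an edge to its truncation.

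An edge is a \emph{bond} if $k_{uv}<|h_u|+|h_v|$. Bonds form the percolation $\mathcal E_0$ of \cite{L}. Their connected components are the \emph{clusters}, and under $\mu_D$ the nonzero clusters have independent fair signs. Suppose that we reveal the clusters of some set. By \eqref{eq:shift} the rest has law $\mu_{D'}$, where the revealed vertices $u$ are frozen and $|h_u|$ is transferred on the edges leaving them.

We import the following from \cite{LO} and \cite[Subsection~13.3]{L}.
\begin{itemize}
\item[(F1)] Under $\mu_D$, both $h$ and the pair $(|h|,\text{bonds})$ are positively associated.
\item[(F2)] The law of $(|h|,\text{bonds})$ under $\mu_D$ decreases stochastically when a vertex is frozen or a truncation is raised.
\item[(F3)] The law of $|h|$ under $\mu_D^\xi$ dominates its law under $\mu_D$.
\end{itemize}
By (F2) and \eqref{eq:L}, both $|h_y|$ and the diameter of the cluster of $y$ have exponential tails, and $\mu_D[h_y=0]\geq c$, uniformly in $D$ and $y$. Infinite domains are treated by freezing everything outside $(-R,R)^2$ and letting $R\to\infty$.

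\begin{lemma}[Mixing]\label{lem:mix}
If $D$ and $D'$ agree on $B_r(y)$, then the restrictions of $\mu_D$ and $\mu_{D'}$ to $B_{r/2}(y)$ are within $Ce^{-cr}$ in total variation.
\end{lemma}
\begin{proof}
We may assume that $D'$ is $D$ with the complement of $B_{r-1}(y)$ frozen. Reveal the clusters of that complement in $\mu_D$. Except with probability $Ce^{-cr}$ they miss $B=B_{3r/4}(y)$, and then (F2) shows that the rest is dominated by $\mu_{D'}$. Hence $0\leq\mu_D[Y]-\mu_{D'}[Y]\leq Ce^{-cr}$ when $Y$ is an absolute height or a bond indicator in $B$. In a monotone coupling all these variables therefore agree with probability $1-Ce^{-cr}$. With a similar probability the clusters meeting $B_{r/2}(y)$ stay inside $B$, and then the signs and capacities can be matched too.
\end{proof}

\subsection{Curves}
A \emph{corner} is a point $u+(\pm\frac14,\pm\frac14)$, and $u\in\Z^2$ is its \emph{vertex}. From each corner there are two \emph{moves} of length $\frac12$ which keep $u$ on the left. One turns counterclockwise around $u$ and \emph{crosses} an edge. The other \emph{follows} the same edge to its other endpoint. Thus the moves run along rows and columns of alternating orientation.

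A \emph{curve} is a self-avoiding path or cycle of moves, and a \emph{contour} is a counterclockwise cycle. A move following an edge shares its start or its end with each move crossing that edge. Hence a family of disjoint curves never both follows and crosses an edge.

An edge is \emph{$j$-open} if $k_{uv}<h_u+h_v-2j$, which forces $h_u,h_v>j$. If $h_u\geq j$, then the capacities for which $uv$ is not $j$-open are exactly those with
\begin{equation}\label{eq:closed}
k_{uv}\geq|h_u-j|+|h_v-j|.
\end{equation}
A curve is \emph{traced at level $j$} if $h>j$ on its vertices, the edges it follows are $j$-open, and the edges it crosses are not. The level is $0$ unless specified. A corner whose vertex has height above $j$ lies on a unique maximal such curve. In particular, the outer boundary of a finite positive cluster is a traced contour.

\begin{definition}[Dobrushin domains]
A \emph{Dobrushin domain} $Q$ is a simple lattice polygon with an entering and an exiting move across its boundary. We write $\Delta(Q)$ for the vector from the entry point to the exit point. A \emph{crosscut} is a curve inside $Q$ from the end of the first move to the start of the second. Boundary vertices get the label $1$ if they lie to the left of the crosscuts, and $0$ otherwise. Interior vertices are free, and interior edges are active and untruncated. Set
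\[
G(Q)=Z_Q^\xi/Z_Q.
\]
\end{definition}

Every configuration of $(Q,\xi)$ traces exactly one crosscut. For $x\in\Z^2$ with $x_1\geq1$, let $Q_x$ be the plane minus the \emph{slits} $(-\infty,0]\times[-1,0]$ and $x+[0,\infty)\times[-1,0]$. It is entered and exited rightwards through the short sides of the slits.

\subsection{Stacks}
A \emph{root} is one of the following, with its ambient domain $D$.
\begin{itemize}
\item A crosscut of a square or of $Q_x$.
\item A \emph{pair} of disjoint crosscuts, one of $Q_x$ and one of a half-turned copy of $Q_{x'}$, where $x_1'=x_1$. The left slit of the copy is $(-\infty,0]\times[d-1,d]$, and the \emph{gaps} $d$ and $d'=d+x_2'-x_2$ are at least $1$. The domain has all four slits, and the crosscuts avoid them.
\item A contour with free vertices, in a simple domain with zero labels.
\end{itemize}
The \emph{left} of a pair is the region between its crosscuts. We write $1_\gamma$ for the indicator of the left of $\gamma$. The labels are always given by $1_\gamma$.

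\begin{definition}[Stacks]
A \emph{stack} $\Gamma$ is a finite tree whose top node is a root and whose other nodes are contours with free vertices. Each child lies weakly to the left of its parent and shares a corner with it, and siblings have disjoint interiors. Let $S$ be the set of vertices of these curves, let $n_e$ be the total number of crossings of $e$, and let $\bar h=\sum_{\gamma\in\Gamma}1_\gamma$. The stack \emph{occurs} if the curves of depth $j$ are traced at level $j$ for all $j$, and $h=\bar h$ on $S$.

The domain $D^\Gamma$ is obtained by freezing $S$ and raising each $\tau_e$ by $n_e$. With $e$ ranging over the active edges of $D$, put
\begin{gather*}
w_0(\Gamma)=\prod_e\big(e^{-V_{\tau_e}(n_e)}-1[e\text{ is followed}]\,e^{-V_{\tau_e}(n_e+2)}\big),\\
w(\Gamma)=w_0(\Gamma)\frac{Z_{D^\Gamma}}{Z_D},\qquad |\Gamma|=|S|+\sum_eV_{\tau_e}(n_e).
\end{gather*}
\end{definition}

The total length of the curves is at most $C|\Gamma|$. Each factor of $w_0$ is comparable to $e^{-V_{\tau_e}(n_e)}$, and $w\leq w_0$.

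\begin{lemma}\label{lem:stack}
Let $D$ be finite. If a root is traced, then exactly one stack with that root occurs. Moreover $Z_D^\xi[\Gamma\text{ occurs}]=w_0(\Gamma)Z_{D^\Gamma}$, and given that $\Gamma$ occurs, $g=h-\bar h$ has law $\mu_{D^\Gamma}$.
\end{lemma}
\begin{proof}
Let $\gamma$ have depth $j$. Its children must be the curves traced at level $j+1$ through those corners of $\gamma$ where $h>j+1$. Each of these bounds a $(j+1)$-open component on the left of $\gamma$, and touches the unbounded region on the right of $\gamma$. They are therefore outer boundaries, and none surrounds another. Iterating this gives the unique stack.

Consider an edge $e=uv$, and suppose that $j$ curves have all of $e$ on their left. If $e$ is crossed, then the strongest condition comes from a crossing at level $j$. By \eqref{eq:closed} it reads $k_e\geq n_e+|g_u-g_v|$. The same formula is the only lower bound on $k_e$ when $n_e=0$. If $e$ is followed, then it is followed at level $j-1$, and the strongest condition is $k_e\leq n_e+1$. Summing over the capacities with \eqref{eq:shift} proves the rest.
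\end{proof}

\section{Statements of Ingredients I--IV}\label{sec:statements}

\begin{lemma}[Repulsion inequality]\label{I}
Let $D$ be a finite domain with labels $\xi$, and let $Q_1,\dots,Q_r$ be Dobrushin domains, possibly overlapping. Suppose that:
\begin{itemize}
\item[(a)] each frozen vertex of $D$ inside $Q_i$ is joined to $\partial Q_i$ by inert edges;
\item[(b)] the vertex at which each $Q_j$ is entered is frozen, or is interior to no $Q_i$.
\end{itemize}
Let $A$ be the event that the $Q_i$ have disjoint traced crosscuts which cross no inert edge. Then
\[
Z_D^\xi[A]\leq Z_D\prod_iG(Q_i).
\]
\end{lemma}

\begin{lemma}[Peierls estimate]\label{II}
Uniformly in the ambient domain, $\sum_\Gamma w(\Gamma)e^{c|\Gamma|}\leq C$. The sum is over all stacks whose root is a crosscut, or a pair, or a contour through a given corner.
\end{lemma}

This bound is uniform in the cutoff $R$. Thus $G(x):=\lim_RG(Q_x\cap[-R,R]^2)$ is the sum of $w$ over the stacks in $Q_x$. By Lemma~\ref{I}, the sum of $w$ over the pairs with data $(d,x,x')$ is at most $G(x)G(x')$.

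A superscript $U$ means that $V$ is replaced by $V+U$ in all weights. For a finite interval $I\subset\Z$, let $N_I(D)$ be the number of frozen vertices in $I\times\Z$.

\begin{lemma}[Locality]\label{III}
There are real functions $\phi_I(D)$, defined when $N_I(D)<\infty$, such that for all stacks in slit domains or in $\Z^2$,
\begin{equation}\label{eq:phi}
\frac{Z_{D^\Gamma}}{Z_D}=\exp\sum_I\big(\phi_I(D^\Gamma)-\phi_I(D)\big),\qquad|\phi_I|\leq\theta_IN_I,\qquad\theta_I=Ce^{-c|I|}.
\end{equation}
The function $\phi_I$ depends only on the domain in $I\times\Z$. It is covariant under translations and half-turns, and additive over frozen sets at distance more than $2|I|$.

On simple domains, $\phi_I$ extends to a holomorphic function $\phi_I^U$ on a fixed ball around $0$ in $\B_V$. The extension has the same properties, and \eqref{eq:phi} holds for $Z^U$ in slit domains. The free energy extends holomorphically to this ball.
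\end{lemma}

\begin{definition}[Step free energy]
Let $\W$ be the set of $t\in\R^2$ such that $\max_QG(Q)e^{t\cdot\Delta(Q)}\leq e^{o(n)}$, where $Q$ ranges over the squares of side $n$. Set $\sigma(x)=\max_{t\in\W}t\cdot x$.
\end{definition}

The set $\W$ is closed and convex, and has the symmetries of the lattice. It contains a neighbourhood of $0$ by Lemma~\ref{II}, and it is bounded by Lemma~\ref{lem:basic} below. Let $a=\sigma(0,1)$, and for $|s|<a$ let $\varphi(s)=\max\{t_1:(t_1,s)\in\W\}>0$. From now on $t$ denotes a point $(\varphi(t_2),t_2)$ with $|t_2|<a$, and constants may depend on it.

We consider three families of stacks, each with a \emph{displacement} $X$:
\begin{enumerate}
\item crosscuts of $Q_x$, for all $x$, with $X=x$;
\item pairs with a given left gap $d$, for all $x$ and $x'$, with $X=x+x'$;
\item contours in $\Z^2$ which surround $0$ and a distinguished vertex $x$ with $x_1\geq1$, with $X=2x$.
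\end{enumerate}
An integer $0<b<x_1$ is a \emph{cut} if the strip $[b-\frac12,b+\frac12]\times\R$ meets the stack only in one horizontal segment of the root (family 1), or in two such segments (families 2 and 3). In the latter case the \emph{gap} at $b$ is the number of vertices between the segments.

\begin{lemma}[Density of cuts]\label{IV}\leavevmode
\begin{itemize}
\item[(i)] There is $\delta>0$ such that, for each family and uniformly in $d$,
\[
\sum_{|\Gamma|\leq N}w(\Gamma)e^{t\cdot X}\leq e^{o(N)},\qquad
\sum_{\Gamma\text{ has fewer than }\delta|\Gamma|\text{ cuts}}w(\Gamma)e^{t\cdot X+\delta|\Gamma|}\leq C.
\]
\item[(ii)] We have $\sum_xG(x)e^{t\cdot x+\eps x_1}=\infty$ for each $\eps>0$.
\item[(iii)] For each $\eps>0$ we have $\sigma_{V'}\geq(1-\eps)\sigma_V$ for all $V'$ in a $\mathcal T$-neighbourhood of $V$.
\end{itemize}
\end{lemma}

\section{Renewal structure of steps}\label{sec:renewal}

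\subsection{Factorisation}
Consider one of the three families. Let $D_-$ and $D_+$ be the domains which keep only the left or the right slits of $D$; in family 3 both are $\Z^2$. Put
\begin{equation}\label{eq:tilde}
\tilde w(\Gamma)=w_0(\Gamma)\exp\sum_I\big(\phi_I(D^\Gamma)-\phi_I(D_-)-\phi_I(D_+)\big).
\end{equation}
The difference $\phi_I(D)-\phi_I(D_-)-\phi_I(D_+)$ vanishes unless $I\supset[0,x_1]$. Hence $\log(\tilde w/w)=O(e^{-cx_1})$. Write $\tilde G(x)$ for the corresponding version of $G(x)$.

Set $\phi_I'=\phi_I+2\theta_IN_I$, which lies between $\theta_IN_I$ and $3\theta_IN_I$. Using $\phi'$ in \eqref{eq:tilde} adds a constant factor for each newly frozen vertex, and we compensate for this in $w_0$. Given $\Gamma$, \emph{mark} each interval independently with probability $1-e^{-\phi_I'(D^\Gamma)}$. A \emph{renewal} is a cut which lies in no marked interval.

Multiply $\tilde w(\Gamma)$ by the probability that the renewals are exactly $b_1<\dots<b_j$, where $j\geq1$. The intervals containing some $b_i$ must be unmarked, and this cancels their factors $e^{\phi_I'(D^\Gamma)}$. Every other interval sees only one of the $j+1$ \emph{pieces} into which the $b_i$ divide $\Gamma$. The product therefore factorises over the pieces. The terms $\phi'_I(D_\mp)$ go to the two end pieces and keep their weights finite. The factor of $w_0$ in a cut column is shared equally between the two sides. A middle piece has weight
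\begin{equation}\label{eq:middle}
w_0\sum_{\mathcal I}\prod_{I\in\mathcal I}(e^{\phi_I'}-1),
\end{equation}
where $\mathcal I$ ranges over the sets of intervals strictly between its ends which cover all its cuts. Pieces can be concatenated freely, as long as the gaps match. The displacement is additive over pieces, if we add up the displacements of the two sides in families 2 and 3. The size $|\Gamma|$ is additive too.

\begin{lemma}\label{lem:tails}
The sum of $(\text{weight})\cdot e^{t\cdot X+c\cdot\text{size}}$ is bounded for each kind of piece, and also for the stacks without renewal. In family 2 the bound is uniform in the left gap.
\end{lemma}
\begin{proof}
Let $\Gamma$ have size $N$ and at least $\delta N$ cuts. We claim that it has at most two renewals with probability at most $Ce^{-cN}$.

Let $Y$ be the total length of the marked intervals which are longer than $r$ and contain a cut. By \eqref{eq:phi}, $\mathbb E[e^{cY}]\leq e^{\eps_rN}$ with $\eps_r\to0$. For large fixed $r$ we thus have $Y\leq\delta N/4$, except with probability $e^{-cN}$. Next, the sum of $\sum_{I\ni b}\phi_I'$ over the cuts $b$ is at most $CN$. So all but $\delta N/4$ cuts have $\sum_{I\ni b}\phi_I'\leq4C/\delta$. When $Y\leq\delta N/4$, we can choose $cN$ such cuts which are more than $r$ apart and lie in no long marked interval. Given the long intervals, they are renewals independently, each with probability at least $e^{-4C/\delta}$. The claim follows.

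With Lemma~\ref{IV}(i) we obtain
\[
\sum_\Gamma\tilde w(\Gamma)e^{t\cdot X+c|\Gamma|}\,\mathbb P[\text{at most two renewals}]\leq C.
\]
In families 1 and 2, we complete any piece to such a stack by adding straight end pieces of length one. Their weights are bounded below uniformly in the gap. Family 3 has the same middle pieces as family 2. An end piece of family 3 can be joined to the half-turned image of any other with the same gap. This bounds the square of the sum for each gap. Since the gap is at most the size, we can then sum over the gap after reducing $c$.
\end{proof}

\subsection{One step}
Let $q(z)$ be the sum of $(\text{weight})\cdot e^{z\cdot X}$ over the middle pieces of family 1. For real $z$ near $t$,
\begin{equation}\label{eq:ren}
\sum_x\tilde G(x)e^{z\cdot x}=q_0(z)+q_-(z)q_+(z)\sum_{j\geq0}q(z)^j,
\end{equation}
where $q_0$ accounts for the stacks without renewal and $q_\pm>0$ for the end pieces. All four functions are holomorphic near $t$ by Lemma~\ref{lem:tails}.

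\begin{proposition}\label{prop:one}
We have $q(t)=1$. The function $\varphi$ is analytic on $(-a,a)$, with $\varphi''<0$. The boundary of $\W$ is an analytic curve of positive curvature, and the range of $\varphi'$ contains a neighbourhood of $[-1,1]$.
\end{proposition}
\begin{proof}
If $q(t)>1$, then finitely many pieces have tilted weights of sum above $1$. Concatenating them contradicts the first bound of Lemma~\ref{IV}(i). If $q(t)<1$, then \eqref{eq:ren} contradicts Lemma~\ref{IV}(ii).

Hence $q(\varphi(s),s)=1$ for all $|s|<a$, and $\varphi$ is analytic by the implicit function theorem. Under the probability measure given by the tilted weights,
\[
\varphi''=-\operatorname{Var}(X_2+\varphi'X_1)/\mathbb E[X_1].
\]
This is negative because the displacements $(1,0)$ and $(2,\pm1)$ all occur, and $\mathbb E[X_2+\varphi'X_1]=0$. Since $\varphi$ is even and $\varphi(0)=a$, the boundary point $(s,s)$ on the diagonal has $s<a$. By symmetry $\varphi'(s)=-1$. The lattice symmetries give the rest.
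\end{proof}

\section{Asymptotics of the two-point function (Theorem~\ref{thm:oz})}\label{sec:two}

\subsection{Reduction to contours}
Write $C_f(x)=\mu[f(h_0)f(h_x)]$. For a stack of family 3 and $y\in\{0,x\}$, put $s_y=\mu_{D^\Gamma}[f(\bar h_y+g_y)]$. Since $g_y$ is symmetric, $c\leq s_y\leq\bar h_y\leq C|\Gamma|$. We claim that
\begin{equation}\label{eq:red}
C_f(x)=(1+O(e^{-c|x|}))\,\tilde C(x),\qquad\tilde C(x):=2\sum_\Gamma w(\Gamma)s_0s_x.
\end{equation}
Indeed, only the event that $0$ and $x$ share a cluster contributes to $C_f(x)$. Take this cluster positive, which gives the factor $2$, and sum over its outer boundary $\gamma$. Given that $\gamma$ is traced, now drop the condition that both points lie in its cluster. If exactly one of them does, the contribution vanishes by sign symmetry. If neither does, it lies in $[0,C_f(x)]$ by (F2). Finally, given the stack, the expectation of $f(h_0)f(h_x)$ is $s_0s_x+O(e^{-c|x|})$. For $f=\operatorname{id}$ this follows from (F2), and for $f=\operatorname{sign}$ from Lemma~\ref{lem:mix}.

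For $f=\operatorname{id}$, the factors $s_y=\bar h_y$ belong to the end pieces. For $f=\operatorname{sign}$, freeze the outside of $B_r(y)$ and telescope in $r$. By Lemma~\ref{lem:mix} this gives $\log s_y=\sum_r\chi_r$, where $|\chi_r|\leq Ce^{-cr}$ and $\chi_r$ depends only on $\bar h_y$ and on $D^\Gamma$ in $B_r(y)$. Add $\chi_r+Ce^{-cr}$ to $\phi_I'$ for $I=[y_1-r,y_1+r]$, and divide by the resulting constant. This changes only the end pieces, and the proof of Lemma~\ref{lem:tails} still applies.

\subsection{The gap as a walk on the half-line}
For $d,d'\geq1$, let $L_z(d,d')$, $K_z(d,d')$ and $R_z(d,d')$ be the sums of $(\text{weight})\cdot e^{z\cdot X}$ over the left, middle and right pieces of family 2 with gaps $d$ and $d'$. Let $l_z(d)$ and $r_z(d)$ be the sums for the end pieces of $\tilde C$. They decay exponentially in $d$, and are positive at $z=t$. Then
\begin{equation}\label{eq:Chat}
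\hat C(z):=\sum_{x_1\geq1}\tilde C(x)e^{2z\cdot x}=\hat C_0(z)+\sum_{j\geq0}\langle l_z,K_z^jr_z\rangle.
\end{equation}
The functions $\hat C_0,l,K,r$ are holomorphic near $\{\Re z_1\leq t_1,\ \Re z_2=t_2\}$. By Lemma~\ref{IV}(i), the series converges absolutely when $\Re z_1<t_1$ and $\Re z_2=t_2$.

Now take two independent crosscuts with independent marks, and cut them at their common renewals. By additivity of $\phi_I$, the weights of the pieces are the limits of those in family 2 as $d\to\infty$. They therefore satisfy Lemma~\ref{lem:tails}. Let $p_z(j)$ be the sum over the middle pieces which change the gap by $j$, and let $\bar L_z$ and $\bar R_z$ be the total sums over the end pieces. Put $\hat p_z(\theta)=\sum_jp_z(j)e^{ij\theta}$. We record three facts.
\begin{itemize}
\item[(P1)] The function $p_z$ is even, by half-turn covariance. Also $\hat p_z(0)=1$ when $z_1=\varphi(z_2)$, because two independent aperiodic renewal processes of finite mean meet almost surely.
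\item[(P2)] Let $\Omega=\{\Re z_1\leq t_1,\ \Re z_2=t_2,\ \Im z\in[-\frac\pi2,\frac\pi2]^2\}$. For $z\in\Omega$ and $\theta\in[-\pi,\pi]$, we have $\hat p_z(\theta)=1$ only if $z=t$ and $\theta=0$. Indeed, the two crosscuts can both advance by $(1,0)$, or either can advance by $(2,1)$ while the other advances by $(2,0)$.
\item[(P3)] We have $|K_z(d,d')-p_z(d'-d)|\leq Ce^{-cd-c|d-d'|}$, because middle pieces of size below $d/10$ have the same weight in both models.
\end{itemize}

\begin{lemma}[No bound state and no resonance]\label{lem:res}
Suppose that $0\leq v\leq K_tv$ and that $v(d)$ has a finite limit $\bar v$ as $d\to\infty$. Then $v=0$.
\end{lemma}
\begin{proof}
Let $z=t-(\kappa,0)$ with $\kappa>0$ small. Write $\dot K$ and $\dot p$ for the $z_1$-derivatives of $K_z$ and $\hat p_z(0)$ at $t$. By the repulsion inequality, every bounded $\chi\geq0$ satisfies
\begin{equation}\label{eq:comp}
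\sum_jL_zK_z^jR_z\chi(d)\leq\sum_{x_1=x_1'}(1+Ce^{-cx_1})\tilde G(x)\tilde G(x')e^{z\cdot(x+x')}\chi(d+x_2'-x_2),
\end{equation}
where $\chi=0$ on the nonpositive integers. Without $\chi$, the right side is asymptotic to $\bar L_t\bar R_t/(\kappa\dot p)$ as $\kappa\to0$. Under the normalised weights, $x_2'-x_2$ is symmetric. Up to end effects it is a sum of a diverging number of independent nondegenerate increments, so it leaves every finite set. If $\chi$ has the limit $\bar\chi$ at $+\infty$, then $\kappa$ times the right side of \eqref{eq:comp} thus tends to $\bar L_t\bar R_t\bar\chi/(2\dot p)$.

We have $(1-K_z)v\leq(K_t-K_z)v\leq\kappa\dot Kv$, and $\dot Kv(d)\to\dot p\,\bar v$. Recall that $R_z(d,d)\geq c$. Given $\eps>0$, we can therefore find $\chi$ with $\bar\chi=\dot p(\bar v+\eps)/\bar R_t$ and $\dot Kv\leq R_z\chi$ for all small $\kappa$. Apply $\sum_{j<n}L_zK_z^j$ to the inequality $(1-K_z)v\leq\kappa R_z\chi$. The remainder $L_zK_z^nv$ tends to zero because \eqref{eq:comp} is finite. Letting $n\to\infty$, then $\kappa\to0$, then $\eps\to0$ gives
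\[
L_tv(d)\leq\tfrac12\bar L_t\bar v\qquad\text{for all }d.
\]
The left side tends to $\bar L_t\bar v$ as $d\to\infty$, so $\bar v=0$. Then $L_tv=0$, and $v=0$ because $L_t(d,d)>0$.
\end{proof}

\subsection{The singularity}

\begin{proposition}\label{prop:sing}
The function $\hat C$ extends holomorphically to a neighbourhood of each point of $\Omega\setminus\{t\}$. Near $t$ it is a holomorphic function of $z_2$ and $\omega=\sqrt{\varphi(z_2)-z_1}$, and $B(t_2):=-\partial_\omega\hat C(t)>0$.
\end{proposition}
\begin{proof}
Let $P_z(d,d')=p_z(d'-d)-p_z(d'+d)$, which is the action of $p_z$ on odd sequences. By (P3), $E_z=K_z-P_z$ satisfies $|E_z(d,d')|\leq Ce^{-c(d+d')}$. Fix a small $\eta>0$, and let $\X_\pm$ be the spaces with norms $\sup_d|u(d)|e^{\mp\eta d}$. Then $E_z:\X_+\to\X_-$ is compact and holomorphic in $z$. A right inverse of $1-P_z$ is
\[
T_z(d,d')=\frac1{2\pi}\int_{-\pi}^\pi\frac{e^{i|d-d'|\theta}-e^{i(d+d')\theta}}{1-\hat p_z(\theta)}\,d\theta.
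\]
By (P2), $T_z:\X_-\to\X_+$ is holomorphic near each $z\in\Omega\setminus\{t\}$, and its range consists of sequences tending to zero.

At $z=t$ the even function $1-\hat p_z$ has a double zero at $\theta=0$. For $z$ near $t$ it thus has exactly two zeros $\pm is$ in a fixed neighbourhood of $[-\pi,\pi]$. By (P1) and Weierstrass preparation, $s/\omega$ is holomorphic in $z$ and positive at $t$. Shifting the contour gives
\[
T_z(d,d')=A(z)\frac{e^{-s|d-d'|}-e^{-s(d+d')}}{s}+T_z'(d,d').
\]
Here $A$ and $T'$ are holomorphic in $z$, $A(t)>0$, and $|T'_z(d,d')|\leq Ce^{-c|d-d'|}$. The fraction is entire in $s$, and equals $2\min(d,d')-2s\,dd'+O(s^2)$. Hence $T$ is holomorphic in $(\omega,z_2)$, and $T_t$ maps $\X_-$ to convergent sequences. Moreover $\partial_\omega T=-c\,\iota\otimes\iota$ at $t$, where $\iota(d)=d$ and $c>0$.

Let $z\in\Omega$, and suppose that $u=T_zE_zu$ with $u\in\X_+$. Then $u$ converges and $u=K_zu$. So $|u|\leq K_t|u|$, and $u=0$ by Lemma~\ref{lem:res}. By the Fredholm alternative, $1-T_zE_z$ is invertible for every $z\in\Omega$. For very negative $\Re z_1$, Neumann series give
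\[
\sum_jK_z^j=(1-T_zE_z)^{-1}T_z.
\]
Together with \eqref{eq:Chat}, this yields the required extension.

The $\omega$-derivative of the right side at $t$ is
\[
(1-TE)^{-1}(\partial_\omega T)(1-ET)^{-1}=-c\,u\otimes\tilde u.
\]
Here $u=(1-TE)^{-1}\iota=\iota+TEu$, so $u(d)=d+O(1)$. By transposition $\tilde u(d)=d+O(1)$ too. The entries of $\sum_jK_z^j$ decrease in real $\omega>0$, so $u(d)\tilde u(d')\geq0$ for all $d,d'$. Both sequences are therefore nonnegative. The remaining terms of \eqref{eq:Chat} depend on $\omega$ only through $\omega^2$. Thus $B(t_2)=c\langle l_t,u\rangle\langle\tilde u,r_t\rangle>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oz}]
By symmetry we may take $x_1>0$ with $x_2/x_1$ in a small neighbourhood of $[-1,1]$. By Proposition~\ref{prop:one} there is a unique $t$ with $\varphi'(t_2)=-x_2/x_1$. It is analytic in $x_2/x_1$, and $t\cdot x=\sigma(x)$. The function $\hat C$ is $i\pi$-periodic in each variable, and we invert it one variable at a time.

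Put $z_2=t_2+i\zeta$ with $|\zeta|\leq\pi/2$, and extract the coefficient of $e^{2z_1x_1}$. When $|\zeta|$ exceeds a small constant, Proposition~\ref{prop:sing} shows that this coefficient is $O(e^{-2(t_1+c)x_1})$. For smaller $|\zeta|$, the only singularity with $\Re z_1\leq t_1+c$ is the square-root branch point $z_1=\varphi(z_2)$. Darboux's method then gives the coefficient as
\[
e^{-2x_1\varphi(z_2)}x_1^{-3/2}\Big(\frac{B(z_2)}{2\sqrt{2\pi}}+\frac{B_1(z_2)}{x_1}+\cdots\Big).
\]
This is an asymptotic series with holomorphic coefficients, uniform in $\zeta$.

Multiply by $e^{-2z_2x_2}$ and integrate against $d\zeta/\pi$. The exponent is $-2t\cdot x-x_1(|\varphi''(t_2)|\zeta^2+O(\zeta^3))$. Laplace's method gives
\[
\tilde C(x)=\frac{e^{-2\sigma(x)}}{x_1^2}\Big(\frac{B(t_2)}{2\pi\sqrt{2|\varphi''(t_2)|}}+\cdots\Big),
\]
an asymptotic series in $1/x_1$ whose coefficients are analytic in $t_2$. The estimates are uniform in $t$ by compactness. By \eqref{eq:red} the same expansion holds for $C_f$. Comparison with \eqref{eq:L} gives $\|\cdot\|_V=2\sigma$. The unit ball is the polar of $2\W$, so its regularity follows from Proposition~\ref{prop:one}.
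\end{proof}

\section{Regularity of the mass (Theorem~\ref{thm:mass})}\label{sec:mass}

\begin{proof}[Proof of continuity]
By (F1), (F2) and subadditivity, each $x\in\Z^2\setminus\{0\}$ satisfies
\[
\|x\|_V=\inf_{n,\Lambda}-\tfrac1n\log\mu_\Lambda[0\text{ and }nx\text{ share a cluster}].
\]
This also holds off $\Loc$, where the probability tends to one as $\Lambda\uparrow\Z^2$ \cite[Remark~5.2]{L}. Finite-volume probabilities are $\mathcal T$-continuous by dominated convergence, since $V(a)\geq V(1)|a|$. So $\|x\|_V$ is upper semicontinuous on $\Phi$.

Lower semicontinuity is trivial where the norm vanishes. On $\Loc$ it follows from Lemma~\ref{IV}(iii) and the identity $\|\cdot\|_V=2\sigma$. Finally, seminorms which converge on $\Z^2$ converge uniformly on the circle.
\end{proof}

\begin{proof}[Proof of analyticity]
The statement on the free energy is part of Lemma~\ref{III}. Define $q^U(z)$ by \eqref{eq:middle}, using $w_0^U$ and $\phi_I^U+2\theta_IN_I$. The definition of $\|U\|$ and the Schwarz lemma give
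\[
|w_0^U(\Gamma)|\leq w_0(\Gamma)e^{C\|U\||\Gamma|},\qquad|\phi_I^U-\phi_I|\leq C\|U\|\phi_I'.
\]
The terms of $q^U$ are therefore dominated by those of the real model with weights $w_0e^{C\|U\||\Gamma|}$ and interaction $(1+C\|U\|)\phi'$. That model changes $\tilde w$ by a factor of at most $e^{C\|U\||\Gamma|}$, so the proof of Lemma~\ref{lem:tails} applies to it when $\|U\|$ is small. Hence $q^U(z)$ is holomorphic near $(0,t)$. The equation $q^U(z)=1$ has a holomorphic solution $z_1=\varphi^U(z_2)$.

Now let $U$ be small with $V+U\in\Phi$. Then $V+U\in\Loc$, because this set is open. The same domination shows that \eqref{eq:ren} holds for $V+U$, with $q^U$ and finite end terms. For real $z_2$ near $t_2$, the number $\varphi^U(z_2)$ is thus the abscissa of convergence in $z_1$ of $\sum_xG_{V+U}(x)e^{z\cdot x}$. By Proposition~\ref{prop:one} applied to $V+U$, this abscissa is $\varphi_{V+U}(z_2)$, provided that $|z_2|<a_{V+U}$. Taking $t_2=z_2=0$ shows that $a_{V+U}\to a_V$ as $U\to0$. So the proviso holds for small $U$.

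Finally, for $x$ near a point $x_0$ of the sector $|x_2|\leq x_1$,
\[
\|x\|_{V+U}=2\max_{z_2}\big(x_1\varphi^U(z_2)+x_2z_2\big).
\]
The critical point is nondegenerate, so the critical value is holomorphic in $(U,x)$. The other sectors follow by symmetry.
\end{proof}

\part{Proof of the ingredients}

\section{Ingredient I: The repulsion inequality}

Call an active edge \emph{low} if $h_u+h_v+k_{uv}\leq0$, and \emph{high} otherwise. Both endpoints of a low edge have nonpositive height.

\begin{lemma}\label{lem:basic}
Let $D$ be finite.
\begin{itemize}
\item[(i)] We have $Z_D^\xi\leq Z_D\,\mu_D[\text{no low path joins }\{\xi=0\}\text{ to }\{\xi=1\}]\leq Z_D$. This holds on any graph.
\item[(ii)] The ratio $Z_D^\xi/Z_D$ does not increase if a truncation is raised, or if a vertex is frozen with either label while its edges stay active.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $H$ be the set of vertices joined to $\{\xi=0\}$ by low edges. An edge from $u\in H$ to $v\notin H$ is constrained only by $k_{uv}\geq\max(h_v,1-h_v)-h_u$. Replacing $h$ by $1-h$ off $H$ therefore preserves the weight and the set $H$. This map is injective, and it turns all labels into $0$.

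(ii) Each operation multiplies the weights by a nonincreasing function of $|h_v-j|$, where $j$ is the label involved and $v$ is the vertex being frozen or the other endpoint of the edge. In $Z_D$ the label is $0$. For $j=0$ the claim is then (F3). For $j=1$, first replace $(h,\xi)$ by $(1-h,1-\xi)$.
\end{proof}

Freezing a whole square of side $n$ along a straight crosscut gives $G(Q)\geq e^{-Cn}$. This shows that $\W$ is bounded.

\begin{proof}[Proof of Lemma~\ref{I}]
Let $\alpha=(\alpha_1,\dots,\alpha_r)$ be disjoint crosscuts which cross no inert edge. Let $F_\alpha$ be the set of configurations $(g,k)$ with zero labels such that $g\geq0$ on the vertices of $\alpha$, and
\[
k_{uv}<g_u+g_v+2\ \text{ if $uv$ is followed},\qquad k_{uv}\geq|g_u|+|g_v|+n_{uv}(\alpha)\ \text{ if it is crossed}.
\]

\emph{Step 1: $Z_D^\xi[\alpha\text{ is traced}]\leq Z_D[F_\alpha]$.}
Let $S$ be the union of the $1$-open components of the vertices of $\alpha$. Fix $S$ and the configuration inside it, and put $g=h-1\geq0$ on $S$. By \eqref{eq:closed}, an edge from $u\in S$ to $v\notin S$ is constrained by $k_{uv}\geq g_u+1+|h_v|$ if it is crossed, and by $k_{uv}\geq g_u+|h_v-1|$ if it is not.

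Split each $u\in S$ into one copy per edge. The sum outside $S$ is then a partition function with truncations and with labels in $\{0,1\}$. By Lemma~\ref{lem:basic}(i), it does not decrease when all labels are set to zero. The result is the weight of a subset of $F_\alpha$. These subsets are disjoint, because $S$ is recovered as the union of the clusters of $g$ which meet $\alpha$.

\emph{Step 2: $\sum_{\alpha_r}\mu_D[F_\alpha]\leq G(Q_r)\,\mu_D[F_{\alpha'}]$, where $\alpha'=(\alpha_1,\dots,\alpha_{r-1})$.}
Now let $S$ be the union of the clusters of all vertices which are frozen, belong to $\alpha'$, or are not interior to $Q_r$. Condition on $F_{\alpha'}$, on $S$, on $g|_S$ and on the bonds in $S$. Consider the active edges which meet $S$ and are neither bonds nor followed by $\alpha'$. On each of them, transfer $n_e(\alpha')$ plus the values of $|g|$ at its endpoints in $S$. The conditional law becomes that of a domain $D'$ in which $S$ is frozen and these edges stay active. The remaining edges inside $S$ carry independent capacities.

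By (a) and (b), every vertex of $S$ in $Q_r$ is joined to $\partial Q_r$ by edges which are inert, bonds, or followed by $\alpha'$. On $F_\alpha$, the curve $\alpha_r$ crosses none of these. Hence the restriction $\xi'$ of $1_{\alpha_r}$ to $S\cap Q_r$ does not depend on $\alpha_r$.

On $F_\alpha$, add $1_{\alpha_r}$ to $g$ in $Q_r$. The condition on crossed edges makes the result a configuration of $(D',\xi')$ in $Q_r$, with the same weight. From this configuration and the independent capacities we recover $\alpha_r$: it is the curve which $(g+1_{\alpha_r},k)$ traces from the entry of $Q_r$. The sum over $\alpha_r$ of the conditional probabilities of $F_\alpha$ is therefore at most $Z_{D'}^{\xi'}/Z_{D'}$, computed on the interior edges of $Q_r$. By Lemma~\ref{lem:basic}(ii), this ratio is at most $G(Q_r)$.

Sum Step 1 over $\alpha$, and apply Step 2 $r$ times.
\end{proof}

\section{Ingredient II: The Peierls estimate}\label{sec:II}

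\subsection{Crossing a rectangle}

\begin{lemma}\label{lem:rect}
If $Q$ is an $\ell\times3\ell$ rectangle which is entered and exited through opposite long sides, then $G(Q)\leq Ce^{-\ell^c}$.
\end{lemma}
\begin{proof}
Identify the high edges with their duals. By Lemma~\ref{lem:basic}(i), it suffices to bound the $\mu_Q$-probability that a high path joins the long sides. Given $h$, edges are high independently. By convexity their probabilities increase in $h$. The high edges are therefore positively associated, by (F1).

\emph{The bulk.} In a large box with zero labels, the map of Lemma~\ref{lem:basic}(i) is a weight-preserving involution. If a high circuit surrounds $B_n(0)$, then this ball misses $H$, and on it the map replaces $h$ by $1-h$. Under $\mu$, the probability of such a circuit is thus at most twice the probability that the average of $h$ on $B_n(0)$ is at least $\frac12$. This tends to zero by \eqref{eq:L}.

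We apply \cite[Theorem~1]{KST}: for a positively associated bond percolation with the symmetries of $\Z^2$, the probability of crossing a rectangle the long way is bounded below by a homeomorphism of the probability of crossing it the short way, and the homeomorphism depends only on the aspect ratio. It follows that the probability $\alpha(r)$ of a high path across $B_{2r}(0)\setminus B_r(0)$ tends to zero. Such a path at scale $10r$ contains two well-separated such paths at scale $r$. By Lemma~\ref{lem:mix}, $\alpha(10r)\leq C(\alpha(r)^2+e^{-cr})$. Iterating this, a given edge starts a high path to distance $r$ with probability at most $Ce^{-r^c}$.

\emph{The walls.} By Lemma~\ref{lem:mix}, an edge at distance $j$ from $\partial Q$ starts a high path to distance $j/4$ with $\mu_Q$-probability at most $Ce^{-j^c}$. We may thus assume that our path stays within $\sqrt\ell$ of $\partial Q$. It then runs along the middle third of a short side.

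On that third, erect perpendicular lattice segments of length $\lceil\sqrt\ell\rceil+1$, spaced $20\sqrt\ell$ apart. Call a segment \emph{shut} if its first $j_0$ edges are low, and for each $j>j_0$ its $j$-th edge starts no high path to distance $j/4$. For large fixed $j_0$ this has probability at least $c$, by positive association. Our path crosses no shut segment. Reveal the clusters around the segments one by one. Except with probability $Ce^{-c\sqrt\ell}$, all clusters have diameter below $\sqrt\ell$. As long as this holds, Lemma~\ref{lem:mix} shows that the next segment is shut with conditional probability at least $c/2$. There are $c\sqrt\ell$ segments, and the lemma follows.
\end{proof}

\subsection{Nested contours}
Tile the plane by \emph{blocks} of side $\ell$, and call a curve \emph{large} if its diameter exceeds $10\ell$. Suppose that disjoint large curves together meet every block of a set $Y$. Choose at least $|Y|/9$ of these blocks whose concentric $3\ell$-squares do not overlap. Next to each of them, one of the curves crosses one of four rectangles as in Lemma~\ref{lem:rect}. Summing over the rectangles and their entries and exits gives
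\begin{equation}\label{eq:blocks}
\sum\prod_iG(Q_i)\leq\eps_\ell^{|Y|},
\end{equation}
where $\eps_\ell$ decays faster than any power of $\ell$.

A \emph{plan} is a finite forest in which each node $i$ carries a corner and a set $Y_i$ of blocks. A configuration \emph{realises} the plan if two conditions hold. First, for each node $i$ of depth $j\geq0$, the curve traced at level $j$ through its corner is a large contour which meets all blocks of $Y_i$. Second, these contours are nested according to the forest, and unrelated nodes have disjoint interiors.

\begin{lemma}\label{lem:plan}
Let $D$ be a finite ambient domain, and let $\gamma$ be the traced crosscut, the traced pair, or the traced contour through a given corner. Fix a plan, and Dobrushin domains $Q_1,\dots,Q_r$ satisfying (b) of Lemma~\ref{I}. Let $A$ be the event that:
\begin{itemize}
\item $\gamma$ exists and contains disjoint crosscuts of the $Q_j$;
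\item $(h-1_\gamma,k)$ realises the plan;
\item each top contour of the plan has its interior on a prescribed side of $\gamma$, and its diameter exceeds that of every $Q_j$.
\end{itemize}
Then $Z_D^\xi[A]\leq Z_D\prod_jG(Q_j)\prod_i\eps_\ell^{|Y_i|}$.
\end{lemma}
\begin{proof}
Put $g=h-1_\gamma$. Fix the top contours and the values of $(g,k)$ inside them. These data determine whether the plan is realised. Let $D'$ be obtained by freezing the vertices inside the top contours and making the edges inside them inert. Where a top contour crosses an edge at its vertex $u$, transfer $g_u$ and keep the edge active. Under zero labels the data have weight $w'Z_{D'}$, where $w'$ depends only on the data.

Give the newly frozen vertices the labels $1_\gamma$. These are prescribed, and we call the resulting labelling $\xi'$. A configuration in $A$ with the given data then becomes a configuration of $(D',\xi')$, with its weight divided by $w'$. Indeed, on each active edge the capacity is lowered by the same amount as the sum of the heights, so $0$-openness is preserved. The capacity constraints follow from \eqref{eq:closed}, applied to $h$ on the edges which $\gamma$ crosses and to $g$ on the other edges which a top contour crosses.

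The crosscuts remain traced and cross no inert edge. The condition on diameters gives (a) for $D'$. Lemma~\ref{I} bounds the weight of these configurations by $w'Z_{D'}\prod_jG(Q_j)$. Summing over the data,
\begin{equation}\label{eq:peel}
Z_D^\xi[A]\leq Z_D[\text{the plan is realised}]\prod_jG(Q_j).
\end{equation}

It remains to show that $\mu_D[\text{the plan is realised}]\leq\prod_i\eps_\ell^{|Y_i|}$. Suppose that $h$ realises the plan, and let $\gamma$ be the contour of one top node. Then $h-1_\gamma$ realises the plan with this node deleted, and the forest prescribes the sides. Apply \eqref{eq:peel} and \eqref{eq:blocks}, and use induction on the number of nodes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{II}]
For a stack, record the set $Y_0$ of blocks met by the root. For each other large curve, record the blocks it meets and a corner which it shares with its parent. These curves form a plan, which $h-1_\gamma$ realises when the stack occurs. By Lemma~\ref{lem:plan} and \eqref{eq:blocks}, the stacks with a given record have total weight at most $C\prod_{i\geq0}\eps_\ell^{|Y_i|}$.

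Each $Y_i$ is connected and contains the corner of $i$, except that $Y_0$ may consist of two connected sets containing given corners. Children have distinct corners, which lie in the blocks of their parent. Let $T_n$ be the sum of $\prod_i(e\eps_\ell)^{|Y_i|}$ over such trees with at most $n$ generations and a given top corner. Then
\[
T_{n+1}\leq\sum_{j\geq1}(Ce\eps_\ell)^j(1+T_n)^{4\ell^2j}.
\]
Fix $\ell$ so large that this gives $T_n\leq\ell^{-2}$ for all $n$. A curve which is not large lies, with its descendants, within $10\ell$ of its parent. Hence $|S|\leq C\ell^2\sum_i|Y_i|$, and
\[
\sum_{|S|=n}w(\Gamma)\leq Ce^{-cn}.
\]

A stack is determined by $S$ and the number of crossings at each end of each edge. Indeed, these numbers give $\bar h$ on vertices and edge midpoints, and its value in a face is the minimum over the four surrounding midpoints. There are at most $C^n$ choices of $S$ with $|S|=n$. Since $w\leq w_0$, it follows that $\sum_{|S|=n}w(\Gamma)e^{|\Gamma|/2}\leq C^n$. H\"older's inequality combines the two bounds.
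\end{proof}

\section{Ingredient III: Locality for complex potentials}\label{sec:III}

Let $D$ be finite and simple. A free vertex $x$ is \emph{exposed} if it has a frozen neighbour. Write $D-x$ for $D$ with $x$ frozen, and put $\rho^U(D,x)=Z_D^U/Z_{D-x}^U$. For $U=0$ this equals $1/\mu_D[h_x=0]\in[1,C]$.

\begin{lemma}\label{lem:zero}
There is $\eps>0$ such that the following hold for $\|U\|<\eps$, all finite simple domains, and all exposed vertices. We have $Z_D^U\neq0$ and $|\log(\rho^U/\rho^0)|\leq1$. If $D$ and $D'$ agree on $B_r(x)$, then $|\rho^U(D,x)-\rho^U(D',x)|\leq Ce^{-cr}$.
\end{lemma}
\begin{proof}
\emph{Exploring a ring.} Suppose that $y$ is exposed and $h_y>0$. Consider the traced curve which crosses the edge from $y$ to a chosen frozen neighbour. It is a contour, because $D$ is simple. Lemma~\ref{lem:stack} and sign symmetry give
\begin{equation}\label{eq:rec}
Z_D^U=Z_{D-y}^U+2\sum_\Gamma w_0^U(\Gamma)Z_{D^\Gamma}^U.
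\end{equation}
This is a rearrangement of a series which converges absolutely for $\|U\|<1$. All domains on the right are simple.

Let $x$ be exposed. The ring $\partial B_L(x)$ contains a frozen vertex. Walk around the ring from there, and apply \eqref{eq:rec} at each vertex which is still free. This gives
\[
Z_D^U=\sum_\eta w_0^U(\eta)Z_{D^\eta}^U,
\]
where $\eta$ lists the outcomes and the ring is frozen in $D^\eta$. Let $|\eta|$ be the total size, where the outcome $h_y=0$ counts as $1$. For $U=0$ the outcomes have a probability law $p_D$. Call $\eta$ \emph{near} if it freezes a vertex of $B_{L/2}(x)$, and \emph{far} otherwise.

There are at most $8L$ stages. Each has a conditional exponential tail by Lemma~\ref{II}, and a near outcome needs a stage of size at least $L/2$. So there are $\lambda,c_1>0$, independent of $L$ and $D$, such that
\begin{equation}\label{eq:small}
\sum_{\eta\text{ near}}p_D(\eta)e^{\lambda|\eta|}+e^{-cL}\sum_{\eta\text{ far}}p_D(\eta)e^{\lambda|\eta|}\leq Ce^{-c_1L}.
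\end{equation}
Here $e^{-cL}$ is the error in Lemma~\ref{lem:mix} at distance $L/2$.

\emph{Absence of zeros.} We choose $\delta$ small compared with $\lambda$, then $L$ large, and then $\eps$ small. We prove $Z_D^U\neq0$ and $|\log(\rho^U/\rho^0)|\leq\delta$ by induction on the number of free vertices. If the ring is entirely frozen, then $\rho^U(D,x)$ depends only on $B_L(x)$. It tends to $\rho^0(D,x)$ as $U\to0$, uniformly in the truncations.

Otherwise, explore the ring in the same order in $D$ and in $D-x$. The far outcomes are the same in both. Let $u$ be the value of $\rho^0(\cdot,x)$ for $D$ with the ring frozen. Then
\begin{multline}\label{eq:key}
\rho^U(D,x)-u=\sum_{\eta\text{ far}}w_0^U(\eta)\frac{Z^U_{D^\eta-x}}{Z^U_{D-x}}\big(\rho^U(D^\eta,x)-u\big)\\
+\sum_{\eta\text{ near in }D}w_0^U(\eta)\frac{Z^U_{D^\eta}}{Z^U_{D-x}}-u\sum_{\eta\text{ near in }D-x}w_0^U(\eta)\frac{Z^U_{(D-x)^\eta}}{Z^U_{D-x}}.
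\end{multline}
For far $\eta$, the factor $\rho^U(D^\eta,x)-u$ depends only on $B_L(x)$. It is $O(e^{-cL})$, by Lemma~\ref{lem:mix} and the previous paragraph.

Consider a ratio of partition functions in \eqref{eq:key}. In both of its domains, freeze $x$, the vertices of $\eta$ and their neighbours, one exposed vertex at a time. The two domains then coincide. The ratio is thus a product of at most $C|\eta|$ factors $(\rho^U)^{\pm1}$ in smaller domains, at vertices within $L+|\eta|+1$ of $x$. By induction, its modulus is at most $e^{C\delta|\eta|}$ times its value at $U=0$. The same bound holds for $w_0^U(\eta)$. Now \eqref{eq:small} gives $|\rho^U(D,x)-u|\leq Ce^{-c_1L}$. This holds for $U=0$ as well, which closes the induction.

\emph{Locality.} Let $M(r)$ be the supremum of the differences in the statement. It is bounded. For $r>L+3$, compare \eqref{eq:key} in $D$ and in $D'$. The outcomes with $|\eta|\leq r-L-3$ are common to both. For these, the two terms differ by at most $C|\eta|M(r-L-|\eta|-2)$ times the bound on the term found above. We bound the other terms separately. Take $c'=\min(1/L,\lambda/4)$. Suppose that $M(s)\leq M_0e^{-c's}$ for $s<r$, where $M_0\geq1$. Then \eqref{eq:small} gives $M(r)\leq Ce^{-c_1L}M_0e^{-c'r}$. For large $L$ the bound therefore holds for all $r$, by induction.
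\end{proof}

\begin{proof}[Proof of Lemma~\ref{III}]
Let $D_y$ be $D$ with all vertices lexicographically before $y$ frozen. Put $\psi_y(D)=\log\rho^U(D_y,y)$ if $y$ is free, and $\psi_y(D)=0$ otherwise. Then $\log Z_D^U=\sum_y\psi_y(D)$ for finite $D$.

Let $\psi_{y,r}(D)$ be the value of $\psi_y$ after freezing the complement of $B_r(y)$ and removing the truncations of the edges which leave this ball. Set $\psi_{y,-1}=0$. Then $|\psi_{y,r}-\psi_{y,r-1}|\leq Ce^{-cr}$. For simple domains this is Lemma~\ref{lem:zero}, and for $U=0$ it holds in all domains by Lemma~\ref{lem:mix}. Define
\[
\phi_I^U(D)=\sum_{(y,r):\,[y_1-r,y_1+r]=I}\Big((\psi_{y,r}-\psi_{y,r-1})(D)-(\psi_{y,r}-\psi_{y,r-1})(\Z^2)\Big).
\]
A term vanishes unless $B_r(y)$ contains a frozen vertex. This gives the bound and the additivity. Equation~\eqref{eq:phi} follows by dominated convergence as $R\to\infty$. Averaging with the reversed lexicographic order gives half-turn covariance. Finally, $|\Lambda|^{-1}\log Z_\Lambda^U$ converges along squares to $\lim_r\psi_{0,r}(\Z^2)$, which is holomorphic in $U$.
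\end{proof}

\section{Ingredient IV: The density of cuts}\label{sec:IV}

\subsection{Skeletons}
We split each root into \emph{strands}, which run from left to right. A crosscut is one strand, and a pair consists of two. In family 3, move left from $0$ and right from $x$ until reaching the contour. The strands are the two arcs between the points so found.

Fix a large mesh $m$, and let $|\Gamma|\leq N$. The root crosses some translate of the grid of mesh $m$ at most $CN/m$ times. The \emph{skeleton} consists of this translate and, for each strand, its endpoints and its successive crossings. Joining these points gives one polygonal line for each strand. Let $\lambda(\Gamma)$ be their total length in the norm $\sigma$. Call a child of the root \emph{long} if its diameter exceeds $2m$. Let $\beta(\Gamma)$ be the sum, over the long children, of the number of blocks they meet.

\begin{lemma}\label{lem:skel}
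For each $\eps>0$ and all large $m$, we have $\sum_{|\Gamma|\leq N}w(\Gamma)e^{\lambda(\Gamma)+\beta(\Gamma)}\leq C_me^{\eps N}$. This holds for each of the three families, and for the crosscuts of any square.
\end{lemma}
\begin{proof}
There are at most $C_mN^C(Cm)^{CN/m}$ skeletons. Between consecutive crossings the root is a crosscut of a grid square $Q$. These crosscuts are disjoint, and (b) of Lemma~\ref{I} holds. By the definition and compactness of $\W$, we have $G(Q)\leq e^{o(m)-\sigma(\Delta(Q))}$ uniformly. The parts of the root next to the endpoints change $\lambda$ by $O(m)$.

Apply Lemma~\ref{lem:plan} to these squares and to the plan formed by the long children. The corners of the long children lie in at most $CN/m+4$ squares, which the skeleton determines. The sum of $\prod_i(e\eps_\ell)^{|Y_i|}$ over these plans is therefore at most $\exp(Cm^2(N/m+1)e^{-cm})$. Each of the factors is at most $C_me^{\eps N/3}$ for large $m$.
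\end{proof}

\begin{proof}[Proof of Lemma~\ref{IV}(iii)]
The constants in Lemma~\ref{II} depend on the potential only through a lower bound on $V(1)$ and upper bounds on $G$ for the $\ell\times3\ell$ rectangles. Lemma~\ref{lem:skel} uses in addition $G$ for the squares of side $m$. These finitely many quantities are $\mathcal T$-continuous. So both lemmas hold for $V'$ near $V$, with $\lambda$ measured in $\sigma_V$.

For a square $Q$ of any size, with $\Delta=\Delta(Q)$, split the stacks at size $M|\Delta|$. This gives
\[
G_{V'}(Q)\leq Ce^{-cM|\Delta|}+C_me^{\eps'M|\Delta|-\sigma_V(\Delta)}.
\]
Take $M$ large and then $\eps'$ small. Then $(1-\eps)\W_V\subset\W_{V'}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{IV}(ii)]
Let $Q$ be a square with $\Delta(Q)_1\geq10$. Its entry is not on its right side, and its exit is not on its left side. We can thus place $Q$ inside a translate of some $Q_x$, with the ends of the slits within bounded distance of its entry and exit. Freeze all vertices not interior to $Q$. We can choose their labels to extend those of $Q$, so that only boundedly many further active edges join different labels. Lemma~\ref{lem:basic}(ii) gives $G(Q)\leq CG(x)$, with $|x-\Delta(Q)|\leq C$.

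Suppose that the series converges, and put $t'=t+(\eps,0)$. Then $G(Q)e^{t'\cdot\Delta(Q)}$ is bounded when $\Delta(Q)_1\geq10$, and by reflection also when $\Delta(Q)_1\leq-10$. For the remaining squares it is at most $CG(Q)e^{t\cdot\Delta(Q)}$. Hence $t'\in\W$, contrary to the definition of $\varphi$.
\end{proof}

\subsection{Surgery}

\begin{proof}[Proof of Lemma~\ref{IV}(i)]
Since $(\pm t_1,t_2)\in\W$, every vector $y$ satisfies $\sigma(y)-t\cdot y\geq2t_1\max(-y_1,0)$. Let $\nu$ be the total leftward displacement along the polygonal lines. In all three families,
\begin{equation}\label{eq:sur}
\lambda-t\cdot X\geq2t_1\nu,\qquad\lambda\geq a|X_2|.
\end{equation}
The first bound of (i) now follows from Lemma~\ref{lem:skel}. For the second, consider the stacks with $N-1<|\Gamma|\leq N$. Call a set of them \emph{negligible} if the sum of $w(\Gamma)e^{t\cdot X}$ over it is exponentially small in $N$.

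\emph{Step 1: Most grid lines are good.} By Lemma~\ref{II}, the stacks with $t\cdot X\leq c_0N$ are negligible for some $c_0>0$. By Lemma~\ref{lem:skel}, so are those with $\lambda-t\cdot X+\beta\geq2\eps N$. For the remaining stacks, \eqref{eq:sur} gives
\[
(a-|t_2|)|X_2|\leq t_1X_1+2\eps N,\qquad t_1X_1+a|X_2|\geq c_0N.
\]
Hence $x_1\geq c_2N$ for all small $\eps$, where $c_2>0$ does not depend on $\eps$ or $m$.

Call a vertical grid line at $b\in[5m,x_1-5m]$ \emph{good} if:
\begin{itemize}
\item no strand crosses the slab $[b-m,b]\times\R$ or $[b,b+m]\times\R$ from right to left;
\item no long child meets these two slabs;
\item $\sum_{y\in S}e^{-c\max(|y_1-b|-4m,\,0)}+\sum_eV(n_e)\leq M$, where $e$ ranges over the edges within $4m$ of the line, and $c$ is small compared with the rate in $\theta_I$.
\end{itemize}
The first two conditions exclude at most $C(\nu+\ell\beta)/m\leq C\eps N/m$ lines. The third excludes at most $CN/M$ lines. Fix $\eps$ small, then $m$, then $M$ large. Outside a negligible set, a stack then has at least $c_3N$ good lines which are more than $10m$ apart.

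\emph{Step 2: Creating a cut.} Let $b$ be good. Delete the children of the root which meet the two slabs, together with their descendants. They all lie within $3m$ of $b$. From each strand, delete the part between its first and last visit to the line $b$. This part stays in the two slabs. What remains consists of a part to the left of $b$ and a part to the right. Move the right part four units to the right, together with $x$ and any right slits.

Reconnect each strand across the new slab, with one vertical segment, so that it is horizontal on $[b+\frac32,b+\frac52]$. When there are two strands, each of the two old slabs was crossed exactly once by each. Their orientations then force the same strand to be the lower one on both sides. Let the lower strand pass through the middle at the smaller of its two end heights, and the upper strand at the larger of its two. They are then disjoint. The surviving children keep their side of the root and their shared corners. We obtain a stack of the same family, with a cut at $b+2$.

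Perform this operation at $j$ of the good lines. With constants depending on $M$ and $m$, it has the following properties.
\begin{itemize}
\item The size and the number of cuts grow by at most $Cj$.
\item The tilted weight changes by a factor between $e^{-Cj}$ and $e^{Cj}$. For $w_0e^{t\cdot X}$ this is clear. In \eqref{eq:phi}, only the intervals which meet a modified zone are affected, and the third condition bounds their contribution.
\item Given the result and the positions of the $j$ inserted cuts, there are at most $e^{Cj}$ possible originals. Indeed, each deleted part has bounded size and is attached at one of boundedly many places.
\end{itemize}

\emph{Step 3: Counting.} Let $j=\lceil\delta N\rceil$. Let $\Sigma$ be the tilted weight of the stacks with at least $c_3N$ such good lines and fewer than $j$ cuts. Apply Step 2 to every choice of $j$ lines. For small $\delta$ the results have size at most $2N$, so the first bound of (i) gives
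\[
\binom{\lfloor c_3N\rfloor}{j}e^{-Cj}\,\Sigma\leq\binom{\lceil Cj\rceil}{j}e^{Cj}e^{o(N)}.
\]
Thus $\Sigma\leq(C\delta)^{\delta N}e^{o(N)}$, with $C$ independent of $\delta$. For small $\delta$, the stacks with fewer than $\delta N$ cuts are therefore negligible. Reducing $\delta$ once more gives the stated bound. No constant in this proof depends on $d$.
\end{proof}

\part{Extension to the XY model}

\section{The Poisson potential}

The height function dual to the XY model has the potential $V^\beta(a)=-\log(I_a(\beta)/I_0(\beta))$, where $I_a$ is the modified Bessel function. Whether $V^\beta\in\Phi$ for all $\beta$ is left open in \cite{L}. We check this by the Riccati method for Bessel ratios, as used by Segura \cite{Se}.

\begin{proposition}
We have $V^\beta\in\Phi$ for every $\beta>0$. The mass of the XY model on $\Z^2$ is analytic in $\beta$ on $(0,\beta_{\mathrm{BKT}})$.
\end{proposition}
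\begin{proof}
Put $y_a=I_{a-1}/I_a$. We must show that $y_{a-1}y_{a+1}\leq y_a^2$ for $a\geq1$. Convexity then follows, because $y_a\to\infty$. Write $y_a=e^s$. By the recurrence $y_a=2a/\beta+1/y_{a+1}$, the inequality is equivalent to
\[
F(\beta):=\beta\sinh s-a+\tfrac12-\tfrac12\tanh s\geq0.
\]
Near zero, $F=\beta^2/(4a^2(a+1))+O(\beta^4)$. The Riccati equation reads $s'=(2a-1)/\beta-2\sinh s$. At a zero of $F$ we would therefore have $s>0$ and $s'=-\beta^{-1}\tanh s$, so that $F'=\tanh s/(2\beta\cosh^2s)>0$. Hence $F$ has no first zero, and it stays positive.

By the power series of $I_a$, the functions $\log(y_a(\beta')/y_a(\beta))$ are holomorphic and bounded, uniformly in $a$, for complex $\beta'$ near $\beta$. So $\beta'\mapsto V^{\beta'}-V^\beta$ is holomorphic with values in $\B_{V^\beta}$. The XY mass is half the mass of $V^\beta$ by \cite{L2}, and Theorem~\ref{thm:mass} applies.
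\end{proof}

\end{document}
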